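\documentclass[12pt,fleqn]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\cN}{\mathcal{N}}

\title{Geometric Max-Cut: An Exact Quasi-Polynomial Algorithm in Every Fixed Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent We study the problem of dividing $n$ points in $\R^d$ into two groups so that the sum of the distances between the groups is as large as possible. The problem is known to be polynomial on the line and NP-hard when the dimension is part of the input. Whether it is NP-hard in the plane, or in any fixed dimension, has remained open. We show that for every fixed $d$ all optimal solutions can be found from the pairwise distances using $n^{O(\log^2 n)}$ arithmetic operations. The result holds for the Euclidean norm, the rectilinear norm and every norm in the plane. It also covers maximum bisection and the selection of $k$ points with the smallest average distance. Unless NP has quasi-polynomial algorithms, none of these problems is NP-hard in fixed dimension, subject in the Euclidean case to the usual caveat about comparing sums of square roots. The main step is a structural result: at every level of accuracy, the near-optimal solutions form only quasi-polynomially many clusters.
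\end{abstract}

\section{Introduction}
Splitting a collection of objects into two dissimilar groups is one of the basic tasks of combinatorial optimization and of data analysis. When the dissimilarities are arbitrary, maximizing their sum across the two groups is the \emph{Max-Cut} problem, which appears on the original list of NP-complete problems of \citet{karp}. The same partition minimizes the sum of the dissimilarities within the groups, and in that form the problem is known as \emph{min-sum $2$-clustering} \citep{sahni}.

In many applications the objects are points in a low-dimensional space and the dissimilarities are distances. This structure is known to help with approximation. \citet{vega} give a polynomial-time approximation scheme for Max-Cut in any metric space, and \citet{indyk} gives one for min-sum $2$-clustering. A related problem comes from allocating processors in a parallel computer: choose $k$ of $n$ points so that their average rectilinear distance is as small as possible. \citet{bender} give an approximation scheme for it in every fixed dimension.

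Much less is known about exact solutions. Max-Cut remains NP-hard in general metric spaces \citep{vega} and in Euclidean spaces whose dimension grows with the input \citep{ageev}. \citet{karpinski} solve the problem on the line and in tree metrics and leave higher dimensions open. For points in the plane we are aware of neither a hardness proof nor a subexponential exact algorithm, and the same is true of the processor allocation problem.

We show that in every fixed dimension these problems can be solved exactly with $n^{O(\log^2 n)}$ arithmetic operations. The bound does not depend on the ratio of the largest distance to the smallest. An NP-hardness proof in fixed dimension would therefore give quasi-polynomial algorithms for all of NP, unless it drew its hardness from the numerical task of comparing sums of square roots. We do not determine whether the problems are solvable in polynomial time.

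The exact algorithms closest to ours are the dynamic program of \citet{karpinski} and the algorithms for \emph{squared} Euclidean distances in fixed dimension \citep{inaba}. Our setting differs from theirs in two respects. First, on a line the two sides of any point interact only through the sizes of the groups, and no such summary is available in the plane. Second, a matrix of squared distances has rank at most $d+2$, which forces optimal groups to be separated by a sphere or a hyperplane, whereas a matrix of distances can have full rank. Instead of describing the shape of an optimal solution, we describe how two nearly optimal solutions can differ.

Several of our tools are standard. The objective is convex once the size of the groups is fixed, because the distances are of negative type \citep{schoenberg}. \citet{cevallos} use the same fact to approximate the opposite problem of choosing widely dispersed points. The associated quadratic form is the energy distance of \citet{szekely}, and its expression as an integral over halfspaces is familiar from discrepancy theory \citep{alexander}. We also use Maurey's sampling argument \citep{pisier} and the device of centering at a smallest ball that holds a fixed fraction of the points \citep[see, for example,][]{harpeled}.

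Section~\ref{setting} defines the problems and puts them in a common form. Section~\ref{algorithm} describes the algorithm. Section~\ref{guarantees} states the results and explains why they hold. Section~\ref{practice} deals with finite precision and the consequences for NP-hardness, and Section~\ref{conclusion} lists the questions that remain. All proofs are in the supplementary materials.

\section{Setting}\label{setting}
Fix a dimension $d$ and a norm $|\cdot|$ on $\R^d$. We assume that
\begin{equation}\label{norm}
|x|=\int |\langle x,u\rangle|\,d\sigma(u)\qquad\text{for all }x\in\R^d,
\end{equation}
where $\sigma$ is a finite measure on the unit sphere of the dual norm that is invariant under $u\mapsto -u$. These are the norms that embed isometrically in $L_1$. They include the $\ell_p$ norms for $1\le p\le 2$ and all norms in the plane \citep{bolker}. Constants hidden in the $O(\cdot)$ notation depend only on $d$.

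We are given distinct points $x_1,\dots,x_n\in\R^d$, $n\ge2$, with distances $D_{ij}=|x_i-x_j|$. We are also given real numbers $b_1,\dots,b_n$ and an integer $0\le k\le n$. We identify a subset of $\{1,\dots,n\}$ with its indicator vector and consider the problem
\begin{equation}\label{problem}
\tag{selection}
\max_{s\in\{0,1\}^n}\quad f(s)=\sum_{i=1}^n b_is_i-\sum_{i,j=1}^n D_{ij}s_is_j
\qquad\text{s.t.}\quad \sum_{i=1}^n s_i=k.
\end{equation}
Its value is denoted by $\OPT$. A set $T$ of size $k$ is \emph{$\eta$-optimal} if $f(T)\ge\OPT-\eta$.

The problems from the introduction are special cases. If $b_i=\sum_j D_{ij}$, then $f(T)=\sum_{i\in T,\,j\notin T}D_{ij}$ is the value of the cut. Taking $k=\lfloor n/2\rfloor$ gives maximum bisection, and trying every $k$ gives Max-Cut and min-sum $2$-clustering. If $b=0$, the optimal sets are the sets of $k$ points with the smallest average distance.

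Call $v\in\R^n$ \emph{neutral} if $\sum_i v_i=0$, and write $v(H)=\sum_{i\colon x_i\in H}v_i$ for $H\subseteq\R^d$. Fix any index $z$ and let $H_{u,t}=\{x\colon\langle x-x_z,u\rangle>t\}$. Every neutral vector satisfies
\begin{equation}\label{energy}
\|v\|^2:=-\sum_{i,j=1}^n D_{ij}v_iv_j=4\int\!\!\int_0^\infty v(H_{u,t})^2\,dt\,d\sigma(u).
\end{equation}
Thus $\|\cdot\|$ is a seminorm on neutral vectors that comes from a positive semidefinite bilinear form. We use it to measure the distance between solutions. For the standard basis vectors, $\|e_i-e_j\|^2=2D_{ij}$. For every $c\in\R^n$ and every neutral $v$,
\begin{equation}\label{taylor}
f(c+v)=f(c)+\nabla f(c)\cdot v+\|v\|^2,\qquad \nabla f(c)_i=b_i-2\sum_j D_{ij}c_j .
\end{equation}

This expansion has two consequences. The first is that a real vector close to an optimal set can be turned into a nearly optimal set by sorting.

\begin{lemma}\label{rounding}
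Let $S$ be optimal and let $c\in\R^n$ satisfy $\sum_i c_i=k$. If $T$ has size $k$ and $\nabla f(c)\cdot T\ge\nabla f(c)\cdot S-\tau$, then
\[
\OPT-f(T)+\|T-c\|^2\le\|S-c\|^2+\tau .
\]
\end{lemma}

The second is that two nearly optimal sets must be almost as far apart as the points on which they disagree allow.

\begin{lemma}\label{exchange}
Let $T$ and $T'$ be $\eta$-optimal. If $y\in[-1,1]^n$ is neutral and is supported on the symmetric difference of $T$ and $T'$, then
\[
\|y\|^2\le\|T-T'\|^2+4\eta .
\]
\end{lemma}

\section{Algorithm}\label{algorithm}
The algorithm keeps a list of guesses for the optimal set and improves their accuracy in rounds. Guesses are modified by adding sparse corrections. The family of corrections, $\cN$, consists of all vectors
\[
\sum_{i=1}^{M}\frac{p_i}{m}\,(e_{j_i}-e_z),\qquad z,j_1,\dots,j_M\in\{1,\dots,n\},\quad p_i\in\mathbb{Z},\quad |p_i|\le mn .
\]
The integers $m$ and $M$ are $O(\log n)$ and are specified in Section~\ref{proofprop}. Hence $|\cN|=n^{O(\log n)}$. Every member of $\cN$ is neutral, and $0\in\cN$.

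Initially the list contains one arbitrary set of size $k$, and the accuracy parameter is given by $\rho^2=64n^2\max_{i,j}D_{ij}$. Each round has five steps.
\begin{enumerate}
\item \emph{Round.} Replace each vector $c$ in the list by a set of $k$ indices with the largest values of $\nabla f(c)_i$.
\item \emph{Discard.} Let $V$ be the largest value of $f$ in the list. Delete every set $T$ with $f(T)<V-\rho^2/4$.
\item \emph{Thin.} Scan the list, keeping a set $T$ only if $\|T-T'\|^2>\rho^2/4$ for all sets $T'$ kept so far.
\item \emph{Test.} If $D_{ij}>5\rho^2/2$ for all $i\ne j$, stop and return the sets in the list with the largest value of $f$. Otherwise let $\delta$ be the largest distance $D_{ij}$ that does not exceed $5\rho^2/2$.
\item \emph{Expand.} Replace each set $T$ by all vectors $T+\nu$ with $\nu\in\cN$, and replace $\rho^2$ by $\min\{\rho^2/4,\,64n^2\delta\}$.
\end{enumerate}
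The algorithm uses only the distances and the dimension. It does not need the coordinates of the points or the measure $\sigma$.

\section{Guarantees}\label{guarantees}
Two things have to be established. A correction with only $O(\log n)$ terms must be enough to improve the accuracy by a constant factor. In addition, Steps 2 and 3 must undo the growth of the list caused by Step 5, since there can be polynomially many rounds. Both follow from a single statement about the difference of two nearly optimal sets.

Say that a vector $v$ is \emph{$(a,\rho)$-small} if $v=v'+v''$ for neutral vectors $v'$ and $v''$ such that $|v'(H)|\le a$ for every open halfspace $H$ and $\|v''\|\le\rho$. The first part is measured by counting points, regardless of how far apart they are, and the second part is measured in terms of distances.

\begin{proposition}\label{sparse}
There is a constant $a_0>0$, depending only on $d$, with the following property. Let $a\ge0$ and $\rho>0$. Suppose that $T$ and $T'$ are $\rho^2$-optimal and that $T-T'$ is $(a,\rho)$-small. Then there is $\nu\in\cN$ such that $T-T'-\nu$ is $(a/4,\rho/16)$-small. If $a<a_0$, then $\nu$ can be chosen so that $\|T-T'-\nu\|\le\rho/16$.
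\end{proposition}

The intuition is as follows. If $T-T'$ is small, then $T\setminus T'$ and $T'\setminus T$ are well mixed in space. Suppose that their union were spread out. We could then reassign its points so that the central ones go to one group and the outlying ones to the other. This would produce a vector $y$ much longer than $T-T'$, which Lemma~\ref{exchange} forbids. So, apart from $O(a)$ outliers, the points of disagreement are concentrated around a single center. A small random sample then represents the concentrated points in terms of distances and the outliers in terms of counts.

Applying the proposition $O(\log n)$ times reduces $a$ from $n$ to zero and gives the structural result.

\begin{theorem}\label{clusters}
For every $\rho>0$, the $\rho^2$-optimal sets can be partitioned into $n^{O(\log^2 n)}$ classes such that $\|T-T'\|\le\rho/8$ whenever $T$ and $T'$ belong to the same class.
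\end{theorem}

The number of classes does not depend on $\rho$ or on the positions of the points. After Step 3 the list contains at most one set from each class, however many rounds have been performed. This leads to our main result.

\begin{theorem}\label{main}
For every fixed $d$ and every norm of the form \eqref{norm}, the algorithm of Section~\ref{algorithm} returns all optimal solutions of the \ref{problem} problem. It is deterministic and uses $n^{O(\log^2 n)}$ arithmetic operations and comparisons on the numbers $D_{ij}$ and $b_i$. In particular, this bound holds for Max-Cut, maximum bisection, min-sum $2$-clustering and the selection of $k$ points with the smallest average distance.
\end{theorem}

\section{Practice}\label{practice}
We now turn to what the theorem means on a computer with finite precision, and to its limitations.

\paragraph{Working with integer coordinates.} Rectilinear distances between integer points are integers, so the algorithm can be run exactly. Euclidean distances are square roots, and no polynomial-time method is known for comparing two sums of square roots. This difficulty affects only the final comparison in Step 4, because the other steps tolerate small errors.

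\begin{corollary}\label{bits}
Fix $d$ and consider any of the four problems named in Theorem~\ref{main}, for points whose coordinates are integers of at most $L$ bits. The following can be done on a Turing machine.
\begin{enumerate}
\item[(i)] For the rectilinear norm, an optimal solution can be found in time $n^{O(\log^2 n)}L^{O(1)}$.
\item[(ii)] For the Euclidean norm, a list of $n^{O(\log^2 n)}$ solutions that contains every optimal solution can be found within the same time bound. A solution within an additive error $2^{-p}$ of the optimum can be found in time $n^{O(\log^2 n)}(L+p)^{O(1)}$.
\end{enumerate}
\end{corollary}

\paragraph{Consequences for hardness.} Suppose that NP is not contained in deterministic quasi-polynomial time, as is implied by the exponential time hypothesis. Then none of the four rectilinear problems is NP-hard in any fixed dimension. For the Euclidean problems, there is no NP-hardness reduction that separates the optimal values of yes- and no-instances by as much as $2^{-N^{O(1)}}$, where $N$ is the length of the input. The exact Euclidean decision problems reduce in quasi-polynomial time to comparisons of sums of square roots.

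\paragraph{Dependence on the dimension.} The constant in the exponent that our proof gives is $d^{O(d)}$, and we have not tried to reduce it. It is large even in the plane. The algorithm locates the complexity of these problems, but in its present form it is not a substitute for the approximation schemes.

\section{Conclusion}\label{conclusion}
We have shown that geometric Max-Cut and several related selection problems have exact quasi-polynomial algorithms in every fixed dimension. The reason is that two nearly optimal solutions cannot be finely interleaved over a large region, so there are few essentially different ones.

It remains open whether a polynomial-time algorithm exists, even in the plane. Our argument is also specific to two groups and to norms that embed in $L_1$. It would be interesting to know what happens for min-sum clustering with a fixed number of groups greater than two, and for the $\ell_\infty$ norm in three dimensions.

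\newpage
\appendix

\section{Supplementary materials}

\subsection{Properties of the norm and the objective}

\paragraph{The measure $\sigma$.} Since $\sigma$ lives on the dual unit sphere, $|\langle x,u\rangle|\le|x|$ for all $u$ under consideration. Its total mass is at most $d$. To see this, take an Auerbach basis, that is, a basis of unit vectors $\xi_1,\dots,\xi_d$ whose dual basis also consists of unit vectors. Expanding $u$ in the dual basis gives $1\le\sum_i|\langle \xi_i,u\rangle|$, and by \eqref{norm} the right-hand side has integral $d$.

By the symmetry of $\sigma$, the positive part of $\langle x,u\rangle$ has integral $|x|/2$. The directions with $\langle x,u\rangle\le|x|/(4d)$ contribute at most $|x|/4$ to this integral, and the integrand never exceeds $|x|$. Therefore
\begin{equation}\label{cap}
\sigma\bigl\{u\colon\langle x,u\rangle>|x|/(4d)\bigr\}\ge\tfrac14\qquad\text{for all }x\ne0 .
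\end{equation}

\paragraph{Derivation of \eqref{energy}.} Let $\chi_i$ be the indicator of $x_i\in H_{u,t}$. Then $|\langle x_i-x_j,u\rangle|=\int_{\R}(\chi_i-\chi_j)^2\,dt$. For neutral $v$ we have $\sum_{i,j}v_iv_j(\chi_i-\chi_j)^2=-2v(H_{u,t})^2$, and so
\[
-\sum_{i,j}D_{ij}v_iv_j=2\int\!\!\int_{\R}v(H_{u,t})^2\,dt\,d\sigma(u).
\]
For each $u$, neutrality gives $v(H_{u,t})=-v(H_{-u,-t})$ for all but finitely many $t$. Since $\sigma$ is symmetric, the ranges $t<0$ and $t>0$ contribute equally.

\paragraph{Proof of Lemma~\ref{rounding}.} Both $T-c$ and $S-c$ are neutral. Applying \eqref{taylor} to each and subtracting gives
\[
f(S)-f(T)=\nabla f(c)\cdot(S-T)+\|S-c\|^2-\|T-c\|^2 ,
\]
and the first term on the right is at most $\tau$.\qed

\paragraph{Proof of Lemma~\ref{exchange}.} By \eqref{energy} and \eqref{taylor}, $f$ is convex on the polytope $\{s\in[0,1]^n\colon\sum_is_i=k\}$. The vertices of this polytope are the sets of size $k$, so $f\le\OPT$ on all of it. Let $c=(T+T')/2$. This vector equals $1/2$ on the support of $y$, so both $c+y/2$ and $c-y/2$ lie in the polytope. By \eqref{taylor},
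\begin{align*}
2f(c)+\tfrac12\|y\|^2&=f(c+y/2)+f(c-y/2)\le2\,\OPT,\\
2f(c)+\tfrac12\|T-T'\|^2&=f(T)+f(T')\ge2\,\OPT-2\eta .
\end{align*}
Subtracting the second line from the first proves the lemma.\qed

\subsection{Proof of Proposition~\ref{sparse}}\label{proofprop}
We use the following constants, all of which depend only on $d$:
\[
\alpha=\frac{1}{2(32d+1)^d},\quad
\gamma=\frac{\alpha^2}{128d^2},\quad
\beta=\sqrt{\frac{8d}{\gamma}},\quad
\varepsilon=\frac{\alpha}{4\beta},\quad
\ell=\Bigl\lceil\frac{6144}{\gamma}\Bigr\rceil .
\]
We set $a_0=1/\beta$. The parameters of $\cN$ are
\[
m=\bigl\lceil 2\varepsilon^{-2}(d+2)\ln(n+1)\bigr\rceil,\qquad M=m+\bigl\lceil2\ell(1+\ln n)\bigr\rceil .
\]

Let $\Delta=T-T'$, let $W$ be its support, and let $w=|W|$. If $w=0$, take $\nu=0$. Otherwise $w$ is even, because $T$ and $T'$ have the same size, and $q=\lceil\alpha w\rceil$ satisfies $1\le q\le w/2$.

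\paragraph{Choosing a center.} Among the closed balls that are centered at a point of $W$ and contain at least $q$ points of $W$, take one with the smallest radius. Let $x_z$ be its center and $R_0$ its radius. We use this $z$ in \eqref{energy}. Relabel the points so that $W=\{1,\dots,w\}$ and the distances $r_j=|x_j-x_z|$ satisfy $r_1\ge\dots\ge r_w$. The last $q$ of these distances are at most $R_0$. We claim that
\begin{equation}\label{far}
r_q\ge8dR_0 .
\end{equation}
This is clear if $R_0=0$. Otherwise consider the points of $W$ within distance $8dR_0$ of $x_z$, and choose a maximal subset of them with pairwise distances greater than $R_0/2$. The balls of radius $R_0/4$ around the chosen points are disjoint and lie in a ball of radius $(8d+1/4)R_0$. Comparing volumes shows that there are at most $(32d+1)^d$ of them. The closed balls of radius $R_0/2$ around the chosen points cover all points under consideration. By the minimality of $R_0$, each contains at most $q-1<\alpha w$ points of $W$. Hence fewer than $w/2$ points of $W$ lie within distance $8dR_0$ of $x_z$, and \eqref{far} follows from $q\le w/2$.

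\paragraph{Concentration around the center.} We show that there is an integer $0\le h\le w$ such that
\begin{equation}\label{concentration}
h\le\frac{\beta a}{\alpha}\qquad\text{and}\qquad\sum_{j=h+1}^{w}j\,r_j\le\frac{3\rho^2}{\gamma},
\end{equation}
and such that $h=0$ if $a<a_0$.

If $\lfloor\beta a\rfloor\ge q$, take $h=w$. Then $\alpha h\le q\le\beta a$ and the sum is empty. This case does not arise when $a<a_0$.

Otherwise take $h=\lfloor\beta a\rfloor<q$, which satisfies the first inequality in \eqref{concentration} and is zero when $a<a_0$. Define
\[
R=r_{h+1},\qquad \bar r_j=\min\{r_j,R\},\qquad \Lambda=\sum_{j=1}^{w}j\,\bar r_j .
\]
Note that $R\ge r_q$. Let $y$ be equal to $1$ on the first $q$ points of $W$, to $-1$ on the last $q$ points of $W$, and to $0$ elsewhere. This vector is neutral, so Lemma~\ref{exchange} gives $\|y\|^2\le\|\Delta\|^2+4\rho^2$.

For $t\ge R$, the only points of $W$ that can lie in $H_{u,t}$ are $1,\dots,h$, and $y$ equals $1$ on all of them. Hence $y(H_{u,t})^2\ge\Delta(H_{u,t})^2$ for these $t$, and we may drop this range from both sides of the last inequality. Writing
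\[
J(v)=\int\!\!\int_0^R v(H_{u,t})^2\,dt\,d\sigma(u),
\]
we obtain from \eqref{energy} that $J(y)\le J(\Delta)+\rho^2$.

Decompose $\Delta=v'+v''$ as in the definition of an $(a,\rho)$-small vector. Then $J(v')\le da^2R$ and $J(v'')\le\rho^2/4$. Since $J(\Delta)\le2J(v')+2J(v'')$, it follows that
\[
J(y)\le2da^2R+\tfrac32\rho^2 .
\]
The first $h+1$ terms of $\Lambda$ give $\Lambda\ge(h+1)^2R/2\ge\beta^2a^2R/2$. By the choice of $\beta$ this means that $2da^2R\le\gamma\Lambda/2$, and so
\begin{equation}\label{upper}
J(y)\le\tfrac12\gamma\Lambda+\tfrac32\rho^2 .
\end{equation}

We next bound $J(y)$ from below. For $t>R_0$ the halfspace $H_{u,t}$ contains none of the last $q$ points of $W$, so $y(H_{u,t})$ is the number of $j\le q$ with $x_j\in H_{u,t}$. Let $N(t)$ be the number of $j\le q$ with $r_j/(4d)\ge t$. By \eqref{cap}, $\int y(H_{u,t})\,d\sigma(u)\ge N(t)/4$. By the Cauchy--Schwarz inequality,
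\[
\int y(H_{u,t})^2\,d\sigma(u)\ge\frac{N(t)^2}{16d}.
\]
Now $N(t)^2=\sum_{j\le N(t)}(2j-1)$. For $j\le q$, the set of $t\in(R_0,R)$ with $j\le N(t)$ has length at least $\bar r_j/(4d)-R_0$. This is at least $\bar r_j/(8d)$, because $\bar r_j\ge r_q\ge8dR_0$. Therefore
\begin{equation}\label{lower}
J(y)\ge\frac{1}{128d^2}\sum_{j=1}^{q}j\,\bar r_j\ge\frac{1}{128d^2}\cdot\frac{q(q+1)}{w(w+1)}\,\Lambda\ge\gamma\Lambda .
\end{equation}
The second inequality holds because the sequence $\bar r_j$ is nonincreasing, and the third because $(q+1)/(w+1)\ge q/w\ge\alpha$.

Together, \eqref{upper} and \eqref{lower} give $\Lambda\le3\rho^2/\gamma$. Since $\bar r_j=r_j$ for $j>h$, this proves \eqref{concentration}.

Because $\Delta$ is neutral, we can now write $\Delta=\Delta^{\mathrm{out}}+\Delta^{\mathrm{in}}$ with
\[
\Delta^{\mathrm{out}}=\sum_{j=1}^{h}\Delta_j(e_j-e_z),\qquad
\Delta^{\mathrm{in}}=\sum_{j=h+1}^{w}\Delta_j(e_j-e_z).
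\]
We approximate the two parts separately.

\paragraph{Sampling the outer points.} If $h=0$, let $\nu^{\mathrm{out}}=0$. Otherwise draw $j_1,\dots,j_m$ independently and uniformly from $\{1,\dots,h\}$, and let
\[
\nu^{\mathrm{out}}=\frac{h}{m}\sum_{i=1}^m\Delta_{j_i}(e_{j_i}-e_z).
\]
For a fixed halfspace $H$, the quantity $\nu^{\mathrm{out}}(H)/h$ is an average of $m$ independent variables with values in $[-1,1]$ and mean $\Delta^{\mathrm{out}}(H)/h$. By the inequality of \citet{hoeffding}, it deviates from its mean by more than $\varepsilon$ with probability at most $2\exp(-m\varepsilon^2/2)\le2(n+1)^{-(d+2)}$. Open halfspaces have VC dimension $d+1$, so they cut out at most $(n+1)^{d+1}$ subsets of the points \citep{sauer}. The total failure probability is thus at most $2/(n+1)<1$. We fix an outcome for which
\[
\bigl|(\Delta^{\mathrm{out}}-\nu^{\mathrm{out}})(H)\bigr|\le\varepsilon h\le a/4\qquad\text{for every open halfspace }H .
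\]

\paragraph{Sampling the inner points.} For $h<j\le w$ let $g_j=\lceil j/\ell\rceil$. Let $\zeta_j$ be independent Bernoulli variables with means $1/g_j$, and put
\[
\nu^{\mathrm{in}}=\sum_{j=h+1}^{w}g_j\zeta_j\Delta_j(e_j-e_z).
\]
The variable $g_j\zeta_j$ has mean $1$ and variance $g_j-1\le j/\ell$, and $\|e_j-e_z\|^2=2r_j$. By independence and \eqref{concentration},
\[
\E\,\|\Delta^{\mathrm{in}}-\nu^{\mathrm{in}}\|^2\le\frac{2}{\ell}\sum_{j=h+1}^{w}j\,r_j\le\frac{6\rho^2}{\gamma\ell}\le\frac{\rho^2}{1024}.
\]
Moreover, $\E\sum_j\zeta_j\le\sum_{j=1}^n\ell/j\le\ell(1+\ln n)$. By Markov's inequality, the error $\|\Delta^{\mathrm{in}}-\nu^{\mathrm{in}}\|$ exceeds $\rho/16$ with probability at most $1/4$, and $\sum_j\zeta_j$ exceeds $2\ell(1+\ln n)$ with probability at most $1/2$. We fix an outcome for which neither happens.

The vector $\nu=\nu^{\mathrm{out}}+\nu^{\mathrm{in}}$ is a sum of at most $M$ terms of the form $e_j-e_z$. Their coefficients are multiples of $1/m$ of absolute value at most $n$, so $\nu\in\cN$. The decomposition
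\[
\Delta-\nu=(\Delta^{\mathrm{out}}-\nu^{\mathrm{out}})+(\Delta^{\mathrm{in}}-\nu^{\mathrm{in}})
\]
shows that $\Delta-\nu$ is $(a/4,\rho/16)$-small. If $a<a_0$, then $h=0$ and the first term vanishes.\qed

\subsection{Proof of Theorem~\ref{clusters}}
Call a family of $\rho^2$-optimal sets an \emph{$a$-class} if the difference of any two of its members is $(a,\rho)$-small. The family of all $\rho^2$-optimal sets is an $n$-class, as we can take $v''=0$.

Given an $a$-class, fix a member $T_0$. Assign to each member $T$ a vector $\nu(T)\in\cN$ by applying Proposition~\ref{sparse} to $T$ and $T_0$. If $\nu(T)=\nu(T')=\nu$, then
\[
T-T'=(T-T_0-\nu)-(T'-T_0-\nu)
\]
is $(a/2,\rho/8)$-small, and hence also $(a/2,\rho)$-small. So every $a$-class splits into at most $|\cN|$ families, each of which is an $(a/2)$-class. If $a<a_0$, the last part of the proposition and the same identity give $\|T-T'\|\le\rho/8$ within each of these families.

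Starting from $a=n$, this situation is reached after $O(\log n)$ splittings. The number of resulting classes is at most $|\cN|^{O(\log n)}=n^{O(\log^2 n)}$.\qed

\subsection{Proof of Theorem~\ref{main}}\label{proofmain}
For later use, we allow every quantity that is compared in Steps 1--3 to be computed with an error of at most $\rho^2/200$. These quantities are the values $\nabla f(c)\cdot T$, $f(T)$ and $\|T-T'\|^2$ for sets $T,T'$ of size $k$. We also note that if $T$ and $T'$ have size $k$ and their symmetric difference has diameter at most $\delta$, then
\begin{equation}\label{diameter}
\|T-T'\|^2\le n^2\delta ,
\end{equation}
directly from the definition of $\|\cdot\|$.

\paragraph{The invariant.} Fix an optimal set $S$. We show that at the start of every round the list contains a vector $c$ with $\|S-c\|\le\rho/8$. Initially this follows from \eqref{diameter}. All vectors in the list have coordinate sum $k$, since the corrections are neutral.

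Let $T_1$ be the set that replaces $c$ in Step 1. Lemma~\ref{rounding} applies with $\tau=\rho^2/100$ and gives
\[
\OPT-f(T_1)+\|T_1-c\|^2\le\frac{\rho^2}{64}+\frac{\rho^2}{100}<\frac{\rho^2}{36}.
\]
Thus $T_1$ is $(\rho^2/36)$-optimal and $\|T_1-S\|\le\rho/6+\rho/8<\rho/3$.

In Step 2, both $V$ and the computed value of $f(T_1)$ lie between $\OPT-\rho^2/36-\rho^2/200$ and $\OPT+\rho^2/200$. Hence $T_1$ is not deleted, and every set that remains is $\rho^2$-optimal.

Step 3 keeps either $T_1$ or a set whose squared distance from $T_1$ is at most $\rho^2/4+\rho^2/200<(2\rho/3)^2$. After Step 3, the list therefore contains a $\rho^2$-optimal set $T$ with $\|S-T\|\le\rho$.

If $i\ne j$ belong to the symmetric difference of $S$ and $T$, then Lemma~\ref{exchange} with $y=e_i-e_j$ gives
\begin{equation}\label{close}
2D_{ij}\le\|S-T\|^2+4\rho^2\le5\rho^2 .
\end{equation}
Two different sets of size $k$ differ in at least two indices. So if the algorithm stops in Step 4, then $T=S$. As $S$ was an arbitrary optimal set, the output consists of exactly the optimal sets.

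Suppose that the algorithm continues. The vector $S-T$ is $(0,\rho)$-small, so Proposition~\ref{sparse} provides $\nu\in\cN$ with $\|S-(T+\nu)\|\le\rho/16$. By \eqref{close} and \eqref{diameter} we also have $\|S-T\|\le n\sqrt{\delta}$. Both $T+\nu$ and $T$ are in the list after Step 5. The first satisfies the invariant if the new value of $\rho$ is $\rho/2$, and the second satisfies it if the new value is $8n\sqrt\delta$.

\paragraph{The length of the list.} After Step 3 all sets in the list are $\rho^2$-optimal, and their pairwise squared distances exceed $\rho^2/4-\rho^2/200>\rho^2/64$. By Theorem~\ref{clusters} there are at most $n^{O(\log^2 n)}$ of them. Step 5 multiplies this number by $|\cN|=n^{O(\log n)}$. The work in a round is polynomial in $n$ and in the length of the list.

\paragraph{The number of rounds.} The number $\delta$ in Step 4 takes at most $\binom n2$ values and never increases. After the first round in which a given value occurs, $\rho^2\le64n^2\delta$. That value can occur again only while $\rho^2\ge2\delta/5$, and $\rho^2$ is divided by at least $4$ in every round. Each value therefore occurs in $O(\log n)$ rounds, and there are $O(n^2\log n)$ rounds in total. Running the algorithm for all $k$, as is needed for Max-Cut, costs another factor of $n+1$.\qed

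\subsection{Proof of Corollary~\ref{bits}}
We use a simpler schedule for $\rho$. Start with a power of two that is at least $8n(\max_{i,j}D_{ij})^{1/2}$ and has $O(L+\log n)$ bits. Halve $\rho$ in every Step 5. In Step 4, stop as soon as $5\rho^2<2$, and output the whole list. The invariant of Section~\ref{proofmain} and the bound on the length of the list hold as before. Distinct integer points are at distance at least $1$ in both norms, so by \eqref{close} the final list contains every optimal set. There are $O(L+\log n)$ rounds.

Every vector in the list has entries that are multiples of $1/m$ and are bounded by a polynomial in $n$. In the four problems, $b$ is either zero or the vector of row sums of $D$. Thus every quantity compared in Steps 1--3 is a linear combination of the $D_{ij}$ with coefficients bounded by a polynomial in $n$. It suffices to compute the distances to within $\rho^2/n^{O(1)}$, which takes polynomial time, to keep all errors below $\rho^2/200$.

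For the rectilinear norm we finish by evaluating $f$ exactly on the final list. For the Euclidean norm we evaluate it to within $2^{-p-1}$ and return a set with the largest computed value. For Max-Cut and min-sum $2$-clustering we first merge the lists obtained for all values of $k$.\qed

\end{document}
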